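\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\FM}{\mathsf{FM}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Configuration spaces of topological manifolds]{Homotopy invariance of configuration spaces of even-dimensional topological manifolds}
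\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that homotopy equivalent simply connected closed topological manifolds of even dimension at least $8$ have homotopy equivalent configuration spaces. This holds integrally, for any number of points, and for both ordered and unordered configurations.

Using controlled surgery we pass from one manifold to the other, one prime at a time, by a cyclic branched covering along a fibred knot. We then show that the Galois action on the little disks operad undoes the effect of this covering on configuration spaces.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For a manifold $M$ and a finite set $S$, let
\[
\Conf_S(M)=\{x\in M^S\mid x_s\neq x_t\text{ for }s\neq t\}.
\]
We write $\Conf_n(M)$ when $S=\{1,\dots,n\}$. The symmetric group $\Sigma_n$ acts freely on this space, and the quotient is the unordered configuration space. A homotopy equivalence of manifolds need not be injective, so it induces no map of configuration spaces. Longoni and Salvatore \cite{LS} found homotopy equivalent lens spaces whose configuration spaces have different homotopy types. For simply connected closed manifolds it is a long-standing conjecture that this cannot happen.

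Several weaker invariants are known to depend only on the homotopy type of $M$. This holds for the loop space of $\Conf_n(M)$ by Levitt \cite{Le}, for a high suspension by Aouina and Klein \cite{AK}, and for the equivariant suspension spectrum by Knudsen \cite{Kn} and Malin \cite{Mal}. Campos and Willwacher \cite{CW} and Idrissi \cite{I1} proved the conjecture for the real homotopy type of smooth manifolds. Integrally, Idrissi \cite{I2} recently proved it for at most $c$ points in $c$-connected smooth manifolds, $c\geq 2$, and for a Postnikov truncation in every arity. Cirici and Horel \cite{CH} have results at large primes for certain algebraic varieties.

In this paper we prove the conjecture in all even dimensions $d\geq 8$. We make no assumption on the number of points, and we need neither a smooth nor a PL structure. The proof in \cite{CW} builds a model from a Maurer--Cartan element and shows that its terms of positive loop order vanish. We do not build a model. Surgery theory describes all the manifolds in a given homotopy type, and we show that the modifications leading from one of them to another are invisible to configuration spaces.

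\subsection*{Outline and statement of the main result}

\begin{thm}\label{thm:main}
Let $M$ and $N$ be homotopy equivalent simply connected closed topological manifolds of even dimension $d\geq 8$. Then for every $n$ there is a $\Sigma_n$-equivariant homotopy equivalence
\[
\Conf_n(M)\simeq\Conf_n(N).
\]
In particular, the unordered configuration spaces of $M$ and $N$ are homotopy equivalent.
\end{thm}

The classification of fake complex projective spaces \cite[Chapter 14C]{Wa} then gives the following.

\begin{cor}
All closed topological manifolds homotopy equivalent to $\C P^m$, $m\geq 4$, have the same configuration spaces up to equivariant homotopy equivalence. These homotopy types therefore determine neither the rational Pontryagin classes of a manifold nor whether it has a smooth or PL structure.
\end{cor}

Theorem \ref{thm:main} is deduced from a statement at each prime, in which the equivalences are also compatible with forgetting points.

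\begin{thm}\label{thm:padic}
Let $M$ and $N$ be as above, let $f\colon N\to M$ be a homotopy equivalence and let $p$ be a prime. There are equivalences of $p$-completions
\[
g_S\colon\Conf_S(M)_p\longrightarrow\Conf_S(N)_p,
\]
natural for injections of finite sets, such that $f\circ g_{\{1\}}$ induces the identity on $H^*(M;\Z_p)$.
\end{thm}

We sketch the proof. Write $M$ as the union of a spine $K$, a cylinder $V\times\R$ on a sphere $V$, and a point. The configuration spaces of $M$ can be recovered from those of $V\times\R$, provided we remember approximately where over $K$ each point lies. The manifold $N$ has a similar description, in which $V$ is modified by surgery on a link with very small components. The linking matrix is a quadratic form $\lambda$ spread out over $K$, which encodes the normal invariant of $f$. This way of presenting $N$ is taken from Bryant, Ferry, Mio and Weinberger \cite{BFMW}.

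We prove that the $p$-adic configuration spaces of the cylinder are unchanged by three modifications of $V$:
\begin{enumerate}[(i)]
\item a mod $p$ homology cobordism;
\item regluing along a hypersurface by a high $p$-power of a homeomorphism that acts unipotently on homology;
\item a cyclic branched covering, of degree prime to $p$, along a fibred knot whose monodromy is unipotent mod $p$.
\end{enumerate}
The first two let us work with $\lambda$ modulo $p$. The third is the main step. The angle around the knot and the coordinate along $\R$ combine to a complex coordinate, and the Galois action on configurations in $\C^*$ replaces the monodromy by a power of itself. Finally we show that $\lambda$ is, modulo $p$, the intersection form of such a branched covering. At the prime $2$, where $\lambda$ records the Kervaire classes of $f$, this uses threefold coverings and hermitian forms over $\F_2[s]$.

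\begin{rem}
The use of Galois symmetry in the topology of manifolds goes back to Sullivan \cite{Su1}. Boavida de Brito and Horel \cite{BH} extended the Galois action from the little $2$-disks operad to the little $d$-disks operad, using the product theorem of Boavida de Brito and Weiss \cite{BW2}. Proposition \ref{prop:galois} below is a version of their construction with monodromy and with control.
\end{rem}

\begin{rem}
We do not settle the conjecture in odd dimensions or for $d\leq 6$. In even dimensions surgery obstructions are matrices, which can be lifted freely from $\F_p$ to $\Z$. In odd dimensions they are formations, which cannot. We also do not claim that the integral equivalences of Theorem \ref{thm:main} are compatible for different $n$.
\end{rem}

\subsection*{Plan of the paper}

In Section \ref{sec:control} we set up configuration spaces with control and treat the modifications (i) and (ii). Modification (iii) is the subject of Section \ref{sec:galois}. In Section \ref{sec:algebra} we construct the Seifert matrices of the required knots, and in Section \ref{sec:links} we realize them geometrically. Theorems \ref{thm:padic} and \ref{thm:main} are proved in Section \ref{sec:proof}. The arithmetic argument that assembles the primes is in Appendix \ref{app:arith}.

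\subsection*{Notations and conventions}

Manifolds are topological and oriented, and embeddings of codimension zero preserve orientations. We write $d=2m\geq 8$ and $\eps=(-1)^m$. Diagrams, limits, tensor products and sheaves are meant in the $\infty$-categorical sense, and ``algebra'' means $E_\infty$-algebra. An endomorphism $h$ is unipotent if $h-1$ is nilpotent. A prime $p$ is fixed until Section \ref{sec:integral}.

\section{Configuration spaces with control}\label{sec:control}

Controlled surgery produces objects that are local only up to an error, which can be made arbitrarily small. We handle the errors by working with sequences. From now on manifolds, maps and matrices depend on an index $i\in\mathbb N$, usually omitted. They lie over a \emph{control space}, which does not depend on $i$ and is a locally compact separable metric space of finite dimension.

A family of subsets is \emph{small} if the diameters of their images in the control space tend to $0$ uniformly as $i\to\infty$. A map or homotopy is small if the distance by which it moves images in the control space tends to $0$ uniformly.

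\subsection{Cochains of sequences}

Fix a nonprincipal ultrafilter on $\mathbb N$. Take the ultraproduct of copies of the derived $\infty$-category of $\overline\F_p$-vector spaces (of suitably bounded cardinality), and let $\cD_0$ be the full subcategory of sequences with cohomology in a range of degrees independent of $i$. Put $\cD=\mathrm{Ind}(\cD_0)$. This is a compactly generated stable symmetric monoidal $\infty$-category with a $t$-structure. Its cohomology objects are ind-objects in sequences of vector spaces, and they detect equivalences between bounded objects.

A sequence $X$ of spaces of bounded dimension has a cochain algebra $C^*(X)$ in $\cD$. The endomorphism ring of the unit $\one$ is the ultrapower $k$ of $\overline\F_p$, an algebraically closed field. Perfect $k$-modules form a full monoidal subcategory of $\cD$, and for a constant sequence equal to a finite complex $X$ we have $C^*(X)=C^*(X;k)$.

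We will use Mandell's theorem \cite{Man}, \cite[Section 3.5]{DAG} in the following form. If $X$ is nilpotent of finite type, then the space of algebra maps $C^*(X;k)\to C^*(X';k)$ is the space of maps $X'\to X_p$.

\subsection{Systems of configuration spaces}

A \emph{manifold over $Y$} is a sequence $X$ of manifolds without boundary, of a fixed dimension $\geq 6$, with proper maps $\pi\colon X\to Y$. For a compact set $C\subset Y^S$ put
\[
\cC_S(X)(C)=\colim_{O\supset C}\ C^*\bigl(\Conf_S(X)\cap(\pi^S)^{-1}O\bigr),
\]
where $O$ runs through the open neighborhoods of $C$. By Mayer--Vietoris and \cite[Theorem 7.3.4.9]{HTT}, these are the sections over compact sets of a sheaf of algebras $\cC_S(X)$ on $Y^S$. Forgetting points relates these sheaves along the projections $Y^{S'}\to Y^S$ induced by injections $S\to S'$. We call the whole collection the \emph{system} $\cC(X)$.

A small change of $\pi$ does not change $\cC(X)$, since the two families of neighborhoods are interleaved. Systems can be restricted to open subsets of $Y$. Composing $\pi$ with a proper map $Y\to Y'$ pushes the system forward. Since $Y$ has finite dimension, equivalences are detected on stalks.

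A \emph{box} is a finite family $(O_s)_{s\in S}$ of open subsets of $Y$, any two of which are equal or disjoint. The products $\prod O_s$ form a basis of $Y^S$ closed under intersections. To specify a system or a map of systems it therefore suffices to give it on sufficiently fine boxes, naturally for shrinking and for forgetting indices, and to sheafify.

The \emph{germ} $X_y$ of $X$ at $y\in Y$ is the inverse system of the preimages of the neighborhoods of $y$. Its cochains are defined as the corresponding colimit, and germs at compact subsets are defined in the same way. The preimages are interleaved with interiors of compact manifolds, whose configuration spaces have finite type. Hence the K\"unneth theorem gives for the stalks
\begin{equation}\label{eq:stalk}
\cC_S(X)_{(y_s)}\simeq\bigotimes_{y\in Y}C^*\bigl(\Conf_{\{s\mid y_s=y\}}(X_y)\bigr).
\end{equation}

\begin{lemma}\label{lem:leray}
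If an open embedding of germs is an isomorphism on cohomology, then so is the induced map on $\Conf_S$. If an automorphism of a germ is unipotent on cohomology, then so is the induced automorphism of $\Conf_S$.
\end{lemma}

\begin{proof}
For a manifold $U$, the Leray spectral sequence of $\Conf_S(U)\subset U^S$ is natural for open embeddings. Its $E_2$-term is a sum of shifted copies of the $H^*(U^j)$ with $j\leq|S|$, see \cite[Theorem 1]{To}. The numbers of summands and of differentials are bounded in terms of $S$ and $\dim U$. So the spectral sequence passes to sequences and to germs, and both claims follow.
\end{proof}

\begin{lemma}[Gluing]\label{lem:glue}
Let $X$ and $X'$ be manifolds over $Y=Y_1\cup Y_2$, with $Y_1$ and $Y_2$ open. Equivalences $\cC(X)\simeq\cC(X')$ over $Y_1$ and over $Y_2$ that are homotopic over $Y_1\cap Y_2$ extend to an equivalence over $Y$.
\end{lemma}

\begin{proof}
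Consider the boxes $O$ in which every $O_s$ is contained in $Y_1$ or in $Y_2$, and put $S_j=\{s\mid O_s\subset Y_j\}$. Forgetting points gives a map
\[
\cC_{S_1}(X)(O)\otimes_{\cC_{S_1\cap S_2}(X)(O)}\cC_{S_2}(X)(O)\longrightarrow\cC_S(X)(O).
\]
It is natural in $O$, because shrinking $O$ enlarges $S_1$ and $S_2$. By \eqref{eq:stalk} it is an equivalence on stalks. The given data identify the sources of these maps for $X$ and $X'$.
\end{proof}

Let $\Sigma\subset Y$ be closed. We call $X$ \emph{acyclic along $\Sigma$} if $C^*(X_y)\simeq\one$ for all $y\in\Sigma$. Let $Y^S_\Sigma\subset Y^S$ be the open set of tuples in which no point of $\Sigma$ occurs twice. The next lemma is a controlled form of the Alexander trick for configuration spaces, cf.\ \cite{BW1}.

\begin{lemma}[Filling]\label{lem:fill}
Suppose that $X$ and $X'$ are acyclic along $\Sigma$. Then every equivalence $\cC(X)\simeq\cC(X')$ over $Y\setminus\Sigma$ extends to equivalences of the sheaves $\cC_S$ on $Y^S_\Sigma$, natural in $S$.
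\end{lemma}

\begin{proof}
Consider the boxes $O$ in which every $O_s$ that meets $\Sigma$ is disjoint from the other members, and put $S_0=\{s\mid O_s\cap\Sigma=\emptyset\}$. The map $\cC_{S_0}(X)(O)\to\cC_S(X)(O)$ is natural in $O$. By \eqref{eq:stalk} it is an equivalence on the stalks at all points of $Y^S_\Sigma$. Its source depends only on the system over $Y\setminus\Sigma$.
\end{proof}

\subsection{Cylinders}

Let $K$ be a compact control space and $V$ a connected closed $(d-1)$-manifold over $K$. Then $V\times\R$ is a manifold over $K\times\R$, and the sections of $\cC_{\{1\}}(V\times\R)$ over $K\times\{0\}$ are $C^*(V)$. A map $V\to S^{d-1}$ of degree one gives an algebra map $C^*(S^{d-1})\to C^*(V)$.

\begin{defi}\label{def:sim}
We write $V\sim V'$ if there is an equivalence $\cC(V\times\R)\simeq\cC(V'\times\R)$ over $K\times\R$ of degree one. This means that the induced equivalence $C^*(V)\simeq C^*(V')$ commutes up to homotopy with the algebra maps from $C^*(S^{d-1})$.
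\end{defi}

Twice we will construct an equivalence over a finer control space $K\times Z\times\R$, with $Z$ an interval or a circle, and push it forward. In both cases it will be the identity near a point of $Z$ whose preimage in $V$ has interior. The degree condition then follows by choosing the map to $S^{d-1}$ to be supported in this preimage.

\begin{lemma}[Homology cobordisms]\label{lem:cob}
Let $C$ be a cobordism over $K$ from $V$ to $V'$. Suppose that both inclusions induce isomorphisms on the cohomology of the germs at all points of $K$. Then $V\sim V'$.
\end{lemma}

\begin{proof}
Consider $X=V\times(-\infty,0]\cup C\cup V'\times[0,\infty)$ over $K\times\R$, with $C$ lying over $0\in\R$. For $y\in K$ and compact intervals $J'\subset J$, the germ of $X$ at $\{y\}\times J'$ has the same cohomology as the germ at $\{y\}\times J$. By Lemma \ref{lem:leray} and \eqref{eq:stalk}, the sheaf $\cC_S(X)$ is therefore locally constant along any path on which the $K$-coordinates are fixed and the order relations among the $\R$-coordinates do not change.

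Let $e_t\colon\R\to\R$ be an isotopy of embeddings from the identity to a homeomorphism onto $(-\infty,0)$. The pullback of $\cC_S(X)$ to $(K\times\R)^S\times[0,1]$ along $e$ is constant on the intervals $[0,1]$, so its restrictions to the two ends are canonically equivalent. Hence $\cC(X)\simeq\cC(V\times\R)$, and in the same way $\cC(X)\simeq\cC(V'\times\R)$. For one point these equivalences are the restrictions $C^*(V)\leftarrow C^*(C)\to C^*(V')$. The degree condition holds because the two maps to $S^{d-1}$ extend over $C$.
\end{proof}

The hypothesis holds if $C$ is built from $V$ with small handles and the relative chain complex has a small contraction mod $p$. The germs of this complex and of its dual compute the two relative cohomologies.

\begin{lemma}\label{lem:EM}
Let $F\in\cD$ be bounded, with an action of $\Z^r$ whose generators are unipotent on cohomology. Regard $F$ as a local system on $(S^1)^r$. For a map $\theta\colon E\to(S^1)^r$ from a finite complex, the natural map
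\[
C^*(E)\otimes_{C^*((S^1)^r)}F^{h\Z^r}\longrightarrow\lim_E\theta^*F
\]
is an equivalence.
\end{lemma}

\begin{proof}
Both sides are exact in $F$, and both equal $C^*(E)\otimes F$ if the action is trivial. The Postnikov filtration of $F$ refines to a finite filtration with trivial action on the quotients.
\end{proof}

\begin{lemma}[Continuity]\label{lem:cont}
Fix a closed $(d-2)$-manifold $T$ and a homeomorphism $\varphi$ of $T$ that is unipotent on homology. Let $V$ contain a small family of disjoint copies of $T\times[-1,1]$ that do not cover $V$. Let $V'$ be obtained by cutting along each $T\times\{0\}$ and regluing by $\varphi^{\nu}$, where $\nu=(\nu_i)$ tends to $0$ in $\Z_p$. Then $V\sim V'$.
\end{lemma}

\begin{proof}
We may assume that the map to $K$ is constant on each copy. Add a control coordinate in the circle $[-1,1]/\{\pm1\}$, sending the rest of $V$ to the base point. Then $V$ and $V'$ are identified over the complement of $0$, and also over $(-1,1)$. The two identifications agree over $(-1,0)$ and differ by $\varphi^\nu$ over $(0,1)$. By Lemma \ref{lem:glue} it suffices to show that $\varphi^\nu$ acts homotopically trivially on the system $F$ over $K\times(0,1)\times\R$.

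Let $\Z$ act on $F$ through $\varphi$. By Lemmas \ref{lem:leray} and \ref{lem:EM},
\[
F\simeq\one\otimes_{C^*(S^1)}F^{h\Z}.
\]
Here $F^{h\Z}$ consists of the cochains of the mapping tori of $\varphi$, and $\varphi^\nu$ is the parallel transport $\nu$ times around the circle. So $\varphi^\nu$ is induced by a loop $\gamma$ in the space of algebra maps $C^*(S^1)\to\one$. By Mandell's theorem this space is the $p$-completed circle, so $\gamma\in\Z_p$. The class of $\gamma$ modulo $p^j$ is computed by mapping $S^1$ to a lens space with fundamental group $\Z/p^j$. There the loop $\nu_i$ is nullhomotopic for all large $i$. Hence $\gamma=0$.
\end{proof}

\section{The Galois action and branched coverings}\label{sec:galois}

\subsection{Twisted products with $\C^*$}

Let $W$ be a $(d-2)$-manifold over $Y$ and $h$ a small homeomorphism of $W$. Then $h$ acts on all germs of $W$. We call $h$ \emph{locally unipotent} if it is unipotent on the cohomology of each $W_y$. Let $X(h)\to\C^*$ be the flat bundle with fibre $W$ and monodromy $h$. Using the absolute value on $\C^*$, it is a manifold over $Y\times(0,\infty)$. The map to $Y$ is any map that agrees with the given one up to a small error on the fibres over one turn around the origin.

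\begin{prop}\label{prop:galois}
Let $h$ be locally unipotent and let $\ell>0$ be prime to $p$. There is an equivalence
\[
\cC(X(h))\simeq\cC(X(h^\ell))
\]
over $Y\times(0,\infty)$. Over an open set $Y_1\subset Y$ above which $h=\id$, it is the restriction of an automorphism of $\cC(W|_{Y_1}\times\C)$ over $Y_1\times[0,\infty)$ that depends only on $W|_{Y_1}$ and $\ell$.
\end{prop}

\begin{proof}
\emph{Step 1: a formula for $\cC(X(h))$.}
For a box $J$ of intervals in $[0,\infty)$ put
\[
Z_J=\{z\in\C^S\mid |z_s|\in J_s\}.
\]
Stratify $Z_J$ by the partition of $S$ that records which coordinates agree. For a chain $\alpha=(a_0,\dots,a_r)$ of successively finer partitions, repetitions allowed, let $E_J(\alpha)$ be the space of $r$-simplices of type $\alpha$ in the exit path category of $Z_J$. If no $J_s$ contains $0$, the arguments of the points at the initial vertex define a map
\[
\theta\colon E_J(\alpha)\to(S^1)^{a_0}.
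\]

For a partition $a$ let $F(a)$ be the external tensor product of the sheaves $\cC_b(W)$ over the blocks $b\in a$. This sheaf on $Y^S$ describes tuples in $W$ that are distinct within each block. The group $\Z^a$ acts on it by applying $h$ block by block, compatibly with refinement of $a$. We claim that
\begin{equation}\label{eq:formula}
\cC_S(X(h))(-\times J)\simeq\lim_\alpha\ \lim_{E_J(\alpha)}\theta^*F(a_0),
\end{equation}
naturally in $S$ and $J$. The limit is finite, since only chains without repetitions contribute.

First consider a product $W\times\C$ with the product control map. The fibre of $\Conf_S(W\times\C)\to\C^S$ over a point of type $a$ is $\prod_{b\in a}\Conf_b(W)$. An exit path lifts by keeping the $W$-coordinates constant, and near each configuration the projection is a product. So the projection induces a left fibration of exit path categories. The total space is therefore the homotopy colimit of the fibres over the exit path category of the base \cite[Sections A.6--A.9]{HA}. This remains true over any open subsets of $Y^S$ and $\C^S$, and taking cochains gives \eqref{eq:formula}.

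In general, lift exit simplices by parallel transport. Each simplex winds around $0$ a bounded number of times, so the transport moves the control by a small amount and is defined on germs. This gives a natural map from left to right in \eqref{eq:formula}, which is defined for all open subsets of $(\C^*)^S$ in place of $Z_J$. Both sides are sheaves in this open set, the right side by \cite[Theorem A.7.1]{HA}. Locally the bundle is trivial and the control map is a product up to a small change. This proves the claim.

\emph{Step 2: the dependence on the monodromy.}
By Lemmas \ref{lem:leray} and \ref{lem:EM}, applied to stalks, \eqref{eq:formula} becomes
\begin{equation}\label{eq:formula2}
\cC_S(X(h))(-\times J)\simeq\lim_\alpha\ C^*(E_J(\alpha))\otimes_{C^*((S^1)^{a_0})}F(a_0)^{h\Z^{a_0}}.
\end{equation}
The local systems for $h^\ell$ are pulled back from those for $h$ along multiplication by $\ell$ on the tori. So $\cC(X(h^\ell))$ is given by \eqref{eq:formula2} with $\theta$ replaced by $\ell\theta$. It remains to find an automorphism of the diagram $C^*(E_J(\alpha))$, natural in $S$, $J$ and $\alpha$, that carries $\theta^*$ to $(\ell\theta)^*$.

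\emph{Step 3: the Galois action.}
Let $P=\FM_2$ be the Fulton--MacPherson model of the little $2$-disks operad, with $P(0)=P(1)=*$ and $P(2)=S^1$. Exit simplices are equivalent to systems of nested disks, as in \cite{BW1}. If all $J_s$ are the same interval and it does not contain $0$, we regard the hole of the annulus as an extra disk labeled $0$ and get
\[
E_J(\alpha)\simeq P(a_0\sqcup\{0\})\times\prod_{j=1}^r\ \prod_{b\in a_{j-1}}P(\{b'\in a_j\mid b'\subset b\}).
\]
If the interval contains $0$, the extra input is omitted. A general $J$ gives a product of such spaces over its distinct intervals.

All maps in the diagram are operadic. Removing a partition from $\alpha$ is a composition or a projection. Including several intervals in a larger one inserts the inner pieces successively into the input $0$, and fills this input with the nullary operation when the hole is filled with an empty disk. Forgetting indices also uses the nullary operation. Finally, the component of $\theta$ at $b$ is the forgetful map to $P(\{b,0\})=P(2)$. Thus the diagram $\theta\colon E_J(\alpha)\to P(2)^{a_0}$ is built from the operad $P$ using only finite products and structure maps.

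The group $\mathrm{Gal}(\overline\Q/\Q)$ acts on the profinite completion of the operad of parenthesized braids, which is a model of $P$. The action is compatible with deleting strands, and on $\pi_1P(2)$ it is given by the cyclotomic character \cite{Dr,Fr,Ho}. Pure braid groups are good, so profinite completion does not change their mod $p$ cochains. An element $\sigma$ whose $p$-adic cyclotomic character is $\ell$ therefore gives the required automorphism.

Fix such a $\sigma$ once and for all. Where $h=\id$, the terms of \eqref{eq:formula2} are $C^*(E_J(\alpha))\otimes F(a_0)$ and our equivalence is $\sigma\otimes\id$. This expression also makes sense for intervals containing $0$, which proves the last assertion.
\end{proof}

\subsection{Fibred knots}

Let $V$ be a connected closed $(d-1)$-manifold over $K$. Let $B\times D^2\subset V$, where $B$ is closed and the disks $\{b\}\times D^2$ are small. By a \emph{fibred knot} in $B\times D^2$ we mean a decomposition
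\[
B\times D^2=W_h\cup(B'\times D^2).
\]
Here $W$ is compact with $\partial W=B\sqcup B'$, the homeomorphism $h$ of $W$ is the identity near $\partial W$, and $W_h$ is its mapping torus. We require that the pages are radial near $B\times S^1$, and that the segments $\{w\}\times[0,1]$ in $W_h$ and the disks $\{b'\}\times D^2$ are small.

Let $V_\ell$ be obtained from $V$ by replacing $W_h$ with $W_{h^\ell}$. In other words, we replace $B\times D^2$ by its $\ell$-fold cyclic covering branched along $B'$.

\begin{prop}\label{prop:cover}
If $h$ is locally unipotent over $K$ and $\ell$ is prime to $p$, then $V\sim V_\ell$.
\end{prop}

\begin{proof}
Remove $B$ from $W$ and attach an infinite collar $B'\times[0,\infty)$. Define a proper function $q$ from the result to $(-1,\infty)$ as follows. On a thin collar $B\times(-1,0)$ and on $B'\times(0,\infty)$ it is the collar coordinate. On the rest, which contains the support of $h$, it is $0$.

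Apply Proposition \ref{prop:galois} with $Y=K\times(-1,\infty)$, and write $\rho$ for the absolute value on $\C$. By its last assertion and Lemma \ref{lem:glue}, the equivalence extends to the manifolds
\[
X(h^j)\cup\bigl(B'\times(0,\infty)\times\C\bigr),\qquad j=1,\ell,
\]
which lie over the region where $q>0$ or $\rho>0$. The function $r=\max(q,\rho)$ identifies these manifolds with $R_j\times(0,\infty)$, where $R_j$ is the interior of $W_{h^j}\cup(B'\times D^2)$. Push forward along the proper map $(q,\rho)\mapsto(\min(q,0),\log r)$. We obtain an equivalence
\[
\Phi_W\colon\cC(R_1\times\R)\simeq\cC(R_\ell\times\R)\quad\text{over }K\times(-1,0]\times\R.
\]
Over $(-1,0)$, that is on the collar of $B\times S^1$, it is an automorphism that depends only on $B$.

Now apply the same construction to the trivial knot, with page $W_0=B\times[0,1]$ and monodromy $\id$. This gives an automorphism $\Phi_{W_0}$ of $\cC(R_1\times\R)$ with the same restriction to the collar. Hence $\Phi_W\Phi_{W_0}^{-1}$ is homotopic to the identity there. By Lemma \ref{lem:glue} it extends by the identity over the rest of $V\times\R$.
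\end{proof}

\section{Controlled Seifert matrices}\label{sec:algebra}

\subsection{Controlled algebra}

Let $K$ be a compact simply connected ANR of finite dimension. For a ring $R$, define an additive category $\cA(R)$ as follows. An object is a sequence of finitely generated based free $R$-modules, together with a point of $K$ for each basis element. A morphism is a sequence of matrices that is small, in the sense that the largest distance between two basis elements joined by a nonzero entry tends to $0$. Transposition is an involution on $\cA(R)$.

A \emph{form} is a square matrix $\psi$ in $\cA(R)$, taken modulo matrices $\chi-\eps\chi^T$. It is nonsingular if $\psi+\eps\psi^T$ is invertible in $\cA(R)$. Two nonsingular forms are \emph{Witt equivalent} if they become isometric after adding hyperbolic forms. We write $H$ for an unspecified hyperbolic form. A matrix is \emph{elementary} if it is a finite product, in $\cA(R)$, of signed permutation matrices and of block matrices $\left(\begin{smallmatrix}1&*\\0&1\end{smallmatrix}\right)$ with respect to partitions of the basis.

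We recall three results.
\begin{enumerate}[(A)]
\item For any additive category with involution, the Witt group of nonsingular forms is the cobordism group $L_d$ of $d$-dimensional quadratic Poincar\'e complexes \cite{Ra1}.
\item Let $\mathbb L(R)$ be the connective quadratic $L$-spectrum. There is an assembly map $H_d(K;\mathbb L(R))\to L_d(\cA(R))$, natural in $R$. It subdivides a cycle more and more finely and glues together the Poincar\'e complexes lying over its simplices \cite[Section 3]{Ya}, \cite[Section 5]{PQR}.
\item For $R=\Z$ or $\F_2$, every automorphism in $\cA(R)$ becomes elementary after adding an identity matrix. This is the vanishing of the controlled Whitehead group, see \cite[Theorem 8.4]{Q1} for $\Z$. For general coefficients it follows from squeezing \cite{Pe}, \cite[2.2.1 and 2.3.1]{Q3}, which places the obstruction in $H_1(K;\mathbb K(R))$, and this group vanishes for $\F_2$. The number of factors can be bounded independently of $i$ by \cite[Proposition 3.2]{ACM}.
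\end{enumerate}

\subsection{Construction of the Seifert matrix}

Let $\Gamma_\ell$ be the square matrix of size $\ell-1$ with $1$ on the diagonal, $-1$ directly above it, and $0$ elsewhere. A knot with Seifert matrix $A$ has homological monodromy $\eps A^{-1}A^T$, and its $\ell$-fold branched covering bounds a manifold with form $A\otimes\Gamma_\ell$.

\begin{prop}\label{prop:seifert}
Let $\lambda$ be a nonsingular form in $\cA(\Z)$ whose class lies in the image of the assembly map. There are an integer $\ell$ prime to $p$, equal to $3$ if $p=2$, and an elementary matrix $A$ in $\cA(\Z)$ such that modulo $p$:
\begin{enumerate}[(i)]
\item the matrix $\eps A^{-1}A^T$ is unipotent;
\item the form $A\otimes\Gamma_\ell$ is nonsingular and Witt equivalent to $\lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
Adding a block $\left(\begin{smallmatrix}0&1\\ \eps&0\end{smallmatrix}\right)$ to $A$ does not affect (i) or (ii), and elementary matrices lift from $\F_2$ to $\Z$. By (C) it therefore suffices to find an invertible $A$, over $\Z$ if $p$ is odd and over $\F_2$ if $p=2$.

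\emph{The case of odd $p$.} Take $A=\lambda+\eps\lambda^T$, so that $\eps A^{-1}A^T=1$. The symmetrization of $A\otimes\Gamma_\ell$ is $A\otimes(\Gamma_\ell+\Gamma_\ell^T)$. The second factor is the restriction of the standard form on $\Z^\ell$ to the orthogonal complement of $(1,\dots,1)$. Its Witt class over $\F_p$ is therefore $\ell\langle1\rangle-\langle\ell\rangle$. The Witt group of $\F_p$ is killed by $4$, so this class is $\langle1\rangle$ if we choose $\ell\equiv2\pmod 4$ and $\ell\equiv1\pmod p$.

\emph{The case $p=2$.} The groups $\pi_{2j}\mathbb L(\F_2)$ have order $2$ and are generated by the Arf form $q_0=x^2+xy+y^2$. The odd homotopy groups vanish. A closed, possibly nonorientable, smooth manifold $Q$ of dimension $d-2j$ with a map to $K$ defines a class $[Q]\otimes q_0\in H_d(K;\mathbb L(\F_2))$. Its leading term in the Atiyah--Hirzebruch spectral sequence is $[Q]\in H_{d-2j}(K;\F_2)$. By Thom's theorem every mod $2$ homology class has this form, so these classes generate. The assembly of $[Q]\otimes q_0$ is the product of $q_0$ with the shifted chain complexes of finer and finer triangulations of $Q$. Hence
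\[
\lambda=C\otimes q_0\quad\text{in }L_d(\cA(\F_2))
\]
for some symmetric Poincar\'e complex $C$ in $\cA(\F_2)$.

We now use the ring $\F_2[s]$ with the involution $\bar s=1-s$, familiar from the algebra of Seifert forms \cite{Ra2}. Let $\cA(\F_2)[s]$ be the category whose morphisms are polynomials in $s$ with coefficients in $\cA(\F_2)$. Note that their degrees are bounded independently of $i$. The rank one form $\langle s\rangle$ is nonsingular, since $s+\bar s=1$. So $C\otimes\langle s\rangle$ is a quadratic Poincar\'e complex in $\cA(\F_2)[s]$. By (A) it is cobordant to a nonsingular form $\psi(s)$.

Let $\omega\in\F_4$ be a primitive cube root of unity, so that $\bar\omega=1-\omega$. Setting $s=\omega$ and taking the trace defines a homomorphism
\[
\tau\colon L_d(\cA(\F_2)[s])\to L_d(\cA(\F_2)).
\]
The form $v\mapsto\Tr(\omega\bar vv)$ on $\F_4$ is $q_0$. Hence $\tau(\psi)=C\otimes q_0=\lambda$.

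Next we make $\psi$ linear by Higman's trick. Suppose that its leading term is $s^j\bar x\psi_jx$ with $j\geq2$. Add a hyperbolic form $\bar yz$ and substitute
\[
y\mapsto y+(1-s)x,\qquad z\mapsto z+s^{j-1}\psi_jx .
\]
This cancels the leading term and introduces only terms of degrees $1$ and $j-1$. We may therefore assume $\psi=\psi_0+s\psi_1$. As forms, $(1-s)\psi_0$ and $s\psi_0^T$ are equal, so $\psi=sA$ with $A=\psi_0+\psi_0^T+\psi_1$.

Nonsingularity says that
\[
sA+(1-s)A^T=A^T+s(A-A^T)
\]
has a polynomial inverse. It follows that $A$ is invertible and that $(A^T)^{-1}A-1$ is nilpotent, which proves (i). Finally, for $v=x+\omega y$ we compute
\[
\Tr\bigl(\omega A(\bar v,v)\bigr)=A(x,x)+A(x,y)+A(y,y).
\]
Thus $\tau(\psi)=A\otimes\Gamma_3$, which proves (ii).
\end{proof}

\section{Links and knots in the top cell}\label{sec:links}

Let $M$ be as in Theorem \ref{thm:main}. It has a handle decomposition with one $d$-handle and no $(d-1)$-handles. The complement $M_0$ of the open $d$-handle is the mapping cylinder of a map
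\[
c\colon V=S^{d-1}\longrightarrow K
\]
to a finite CW complex of dimension at most $d-2$, see \cite[Essay III, Section 2]{KS}. We regard $V$ as a constant sequence over $K$.

A closed set of dimension at most $d-2$ cannot separate a connected open subset of $M$. So the preimage under $c$ of a nonempty connected open set is nonempty and connected. In particular, points of $V$ whose images are close can be joined by small arcs. This is the only property of $c$ that we use in this section.

\subsection{Links}

By a \emph{link} $L$ we mean a framed link of $(m-1)$-spheres in $V=V\times\{1\}$, together with a small family of framed immersed $m$-disks in $V\times[0,1]$ bounded by its components. Counting the double points of the disks gives a form $\psi_L$ in $\cA(\Z)$. Let $V_L$ be the result of surgery on $L$ and $C_L$ the trace of the surgery. Both lie over $K$. The trace has a normal map to $V\times[0,1]$ with kernel form $\psi_L$, as in \cite[Theorem 5.8]{Wa}. Adding Hopf links in small balls adds a hyperbolic form to $\psi_L$ and does not change $V_L$.

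\begin{lemma}\label{lem:band}
Let $U$ be a morphism in $\cA(\Z)$ that is invertible mod $p$. For a link $L$ there is a link $L'$ with $\psi_{L'}=U^T\psi_LU$ and $V_{L'}\sim V_L$.
\end{lemma}

\begin{proof}
For each column $y$ of $U$ take $|U_{xy}|$ framed parallel copies of each component $x$ of $L$, oriented according to the sign of $U_{xy}$. Form their band sum along small arcs. These spheres make up a link $L'$, disjoint from $L$, with the required form.

In $V_L$ the components of $L'$ bound disjoint framed disks. So $V_{L\cup L'}$ is the connected sum of $V_L$ with small copies of $S^m\times S^{m-1}$. Starting from $V_{L'}$, attach $m$-handles along $L$ and then $(m+1)$-handles along these spheres $S^m$. This is a cobordism from $V_{L'}$ to $V_L$ with small handles, and its relative chain complex is the map $U$. Lemma \ref{lem:cob} applies.
\end{proof}

\begin{lemma}\label{lem:perturb}
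Let $\mu$ be a form on the module of $\psi_L$, and let $\nu=(\nu_i)$ be positive integers tending to $0$ in $\Z_p$. There is a link $L'$ with $\psi_{L'}\cong(\psi_L+\nu\mu)\oplus H$ and $V_{L'}\sim V_L$.
\end{lemma}

\begin{proof}
Let $Q$ be the boundary connected sum of two copies of $S^{m-1}\times D^m$ and let $T=\partial Q$. Then $H_{m-1}(T)$ has a basis consisting of the longitudes $b_1,b_2$ and the meridians $a_1,a_2$ of $Q$. In $T\times[0,1]$ take the framed spheres $b_1$ and $b_2$, clasp them once, and do surgery on both.

If $u_j$ is the linking sphere of $b_j$, the surgery imposes the relations $b_1=\pm u_2$ and $b_2=\pm u_1$. The classes $b_j$ at the two ends agree, while the classes $a_j$ at the two ends differ by $\pm u_j$. So the result is a simply connected $h$-cobordism. By the $h$-cobordism theorem it is the mapping cylinder of a homeomorphism $\varphi$ of $T$, with
\[
\varphi(b_j)=b_j,\qquad\varphi(a_1)=a_1\pm b_2,\qquad\varphi(a_2)=a_2\pm b_1 .
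\]
In particular $\varphi$ is unipotent on homology.

For each entry $\mu_{xy}$ embed $|\mu_{xy}|$ small copies of $Q$ in $V\setminus L$, all disjoint. Each is a neighborhood of a linking sphere of $x$, a linking sphere of $y$ and a small arc joining them. Perform the above surgery in $\nu$ consecutive collars of each copy of $T$. This defines $L'$. The manifold $V_{L'}$ is $V_L$ reglued by $\varphi^\nu$ along the copies of $T$, so $V_{L'}\sim V_L$ by Lemma \ref{lem:cont}.

In the coordinates dual to the components, each collar adds to the form a term
\[
b_1b_2\pm b_1x\pm yb_2=(b_1\pm y)(b_2\pm x)\pm yx .
\]
This is a hyperbolic plane together with a change by $\pm1$ in the entry $(x,y)$. The sign is determined by the orientation of one of the linking spheres, which we choose to match the sign of $\mu_{xy}$.
\end{proof}

\begin{prop}\label{prop:modp}
Let $\lambda$ be a nonsingular form in $\cA(\Z)$. Let $L$ be a link whose form is nonsingular mod $p$ and Witt equivalent to $\lambda$ mod $p$. Then there is a link $L'$ with $\psi_{L'}\cong\lambda\oplus H$ and $V_{L'}\sim V_L$.
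\end{prop}

\begin{proof}
Add hyperbolic forms to $\psi_L$ and $\lambda$ and lift an isometry from $\F_p$ to $\Z$. We get a matrix $U$, invertible mod $p$, with
\[
U^T\psi_LU=\lambda+p^j\mu
\]
as forms, where $j=1$. Put $\beta=\lambda+\eps\lambda^T$. For any matrix $\xi$, the forms $\xi^T\lambda+\lambda\xi$ and $\beta\xi$ are equal. So replacing $U$ by $U(1-p^j\beta^{-1}\mu)$ gives the same equation with $2j$ in place of $j$, and does not change $U$ mod $p$.

Each such step multiplies the distances involved by at most a fixed constant. We may therefore let the number of steps tend to infinity with $i$, slowly enough that $U$ and $\mu$ stay small. Then $U^T\psi_LU=\lambda+\nu\mu$ with $\nu_i\to0$ in $\Z_p$. Now apply Lemmas \ref{lem:band} and \ref{lem:perturb}.
\end{proof}

\subsection{Realization of Seifert matrices}

\begin{prop}\label{prop:knot}
Let $A$ and $\ell$ be as in Proposition \ref{prop:seifert}. There are a submanifold $B\times D^2\subset V$ and a fibred knot in it with locally unipotent monodromy, such that $V_\ell=V_L$ for a link $L$ with $\psi_L\equiv A\otimes\Gamma_\ell\pmod p$.
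\end{prop}

\begin{proof}
\emph{The page.} Write $A$ as a product of factors as in the definition of an elementary matrix. Embed a graph $G$ in $V$ with one vertex over each basis element and one small edge for each nonzero off-diagonal entry of each factor. Attaching to each entry its edge lifts the factors to matrices whose entries are linear combinations of paths in $G$. Their product $\tilde A$ lifts $A$, and it is elementary as a matrix of small paths.

Let $B$ be the boundary of a thin $(d-2)$-dimensional thickening of $G$ in $V$, and let $B\times D^2$ be a thin tubular neighborhood. The projection $B\to G$ has simply connected fibres, so paths in $B\times D^2$ correspond locally to paths in $G$.

Start with the radial page $B\times[0,1]$. Near each vertex attach an $(m-1)$-handle to its inner boundary, inside a small ball. Each handle determines an $(m-1)$-sphere. By finger moves along the paths occurring in $\tilde A$ and by twisting the handles, arrange that the linking numbers of these spheres with their push-offs, counted with paths, are the entries of $\tilde A$. This is Kervaire's realization of a Seifert matrix \cite[Chapitre II]{Ke}. We obtain a hypersurface $W\subset B\times D^2$ with small handles and $\partial W=B\sqcup B'$. We fix the sign and transposition conventions so that the formula for branched coverings quoted below holds as stated.

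\emph{The monodromy.} Cutting $B\times D^2$ along $W$ gives a cobordism $E$, relative to the boundary, between two copies of $W$. Up to small homotopy equivalences, both $W$ and $E$ are obtained from $B$ by attaching one $(m-1)$-sphere at each vertex. For $E$ these are the linking spheres of the handles. The two inclusions $W\to E$ are given by $\tilde A$ and by its $\eps$-transpose. Hence $E$ is an $h$-cobordism with small deformations, and its torsion, computed with small paths, is elementary.

By the controlled $s$-cobordism theorem \cite{Ch}, \cite[Section 3]{Q2}, such a cobordism of dimension $d-1\geq7$ has a small product structure. No hypothesis on local fundamental groups is involved: the factors of $\tilde A$ prescribe the handle slides, and the paths provide the Whitney disks.

We obtain a fibred knot. Its monodromy $h$ is the identity on $B$ and acts on $H_{m-1}(W,B)$ by $\eps A^{-1}A^T$ or its inverse. This matrix is unipotent in $\cA(\F_p)$. The exact sequence of the pair $(W,B)$ shows that $h$ is locally unipotent.

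\emph{The covering.} Push $W$ into $B\times D^2\times[0,1]$, as a cobordism from the core $B\times\{0\}$ at the bottom to $B'$ at the top. Let $C$ be the $\ell$-fold cyclic covering branched along it. The bottom of $C$ is again $B\times D^2$. Each handle of $W$ contributes $\ell-1$ handles of index $m$ to $C$, attached along small spheres with small nullhomotopies. Extended by a product, $C$ is a cobordism from $V$ to $V_\ell$.

The manifold $C$ is the zero set of a function $y^\ell-t$ on $B\times D^2\times[0,1]\times\C$, where $t$ defines the branch locus. So it has a stable framing, which is invariant up to homotopy under the deck group. By immersion theory this framing provides the attaching spheres with small framed immersed disks. Thus the cobordism is $C_L$ for a link $L$.

The intersection form of $C$ on the handles is
\[
A\otimes\Gamma_\ell+\eps A^T\otimes\Gamma_\ell^T .
\]
This is the classical formula \cite{Ka,DK}. Its proof glues $\ell$ copies of the ambient manifold along $W\times[0,1]$, caps off each sphere of $W$ in two adjacent copies, and reads off the intersections as linking numbers. It applies here because the spheres bound small disks.

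The intersection form determines $\psi_L$ mod $p$ if $p$ is odd. Let $p=2$ and $\ell=3$. Modulo $2$, both $\psi_L$ and $A\otimes\Gamma_3$ refine the intersection form and are invariant under the deck group. For the second form this holds because the deck group acts as multiplication by $\omega$ in the last formula of the proof of Proposition \ref{prop:seifert}. Their difference is an invariant linear form, and it vanishes since $1+\omega+\omega^2=0$.
\end{proof}

\begin{cor}\label{cor:key}
Let $\lambda$ be a nonsingular form in $\cA(\Z)$ whose class lies in the image of the assembly map. There is a link $L$ with $\psi_L\cong\lambda\oplus H$ and $V_L\sim V$.
\end{cor}

\begin{proof}
Propositions \ref{prop:seifert}, \ref{prop:knot} and \ref{prop:cover} give a link $L$ with $V_L\sim V$ whose form is Witt equivalent to $\lambda$ mod $p$. Now apply Proposition \ref{prop:modp}.
\end{proof}

\section{The homotopy type of $M$ and of $\Conf_n(M)$}\label{sec:proof}

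\subsection{The surgery step}

Let $f\colon N\to M$ be a homotopy equivalence, and orient $N$ so that $f$ has degree one.

\begin{prop}\label{prop:surgery}
There is a nonsingular form $\lambda$ in $\cA(\Z)$, with class in the image of the assembly map, that has the following property. If $L$ is any link with $\psi_L\cong\lambda\oplus H$, then $V_L$ is a sphere and bounds a manifold $N_0$ over $K$ such that:
\begin{enumerate}[(i)]
\item the germs of $N_0$ at all points of $K$ are acyclic;
\item there is an orientation preserving homeomorphism $N\cong N_0\cup\mathrm{cone}(V_L)$ under which $f|_{N_0}$ is homotopic to $N_0\to K\subset M$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $f$ is a homeomorphism over the top handle. It then restricts to a normal map to $M_0$ relative to the boundary. The map $M_0\to K$ is cell-like, so controlled surgery with trivial local fundamental groups applies \cite[Sections 4 and 5]{PQR}. Surgery below the middle dimension gives a normally bordant map $M'\to M_0$ that is $m$-connected with small control. Its kernel is a nonsingular form in $\cA(\Z)$, whose class is the assembly of an element of $H_d(K;\mathbb L(\Z))$. Let $\lambda$ be the negative of this form.

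The normal map $M'\cup_VC_L\to M_0$ has kernel form $-\lambda\oplus\psi_L$, on a module that we call $E$. This form is hyperbolic in $\cA(\Z)$. Let $\Lambda$ be a based Lagrangian. The manifold $M'\cup C_L$ is locally simply connected over $K$, up to a small error. So the Whitney trick represents the basis of $\Lambda$ by small disjoint framed embedded spheres in its interior. Let $N_0$ be the result of surgery on them. The kernel of $N_0\to K$ is the complex $\Lambda\to E\to\Lambda^*$, which is split exact in $\cA(\Z)$. This proves (i).

The manifolds $N_0$ and $V_L$ are simply connected, and $V_L$ is a homology sphere because $\psi_L$ is nonsingular. Hence $V_L$ is a sphere, and we obtain a homotopy equivalence
\[
f'\colon N_0\cup\mathrm{cone}(V_L)\to M.
\]
By construction $f$ and $f'$ have the same normal invariant on $M_0$. For simply connected $M$ the surgery exact sequence identifies the topological structure set with $[M_0,G/\mathrm{Top}]$, see \cite{Wa,KS}. So $f$ and $f'$ differ up to homotopy by a homeomorphism, which proves (ii).
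\end{proof}

\subsection{Proof of Theorem \ref{thm:padic}}\label{sec:padic}

Take $\lambda$ from Proposition \ref{prop:surgery} and $L$ from Corollary \ref{cor:key}. Let
\[
Y=K\times[-\infty,\infty]\big/K\times\{\infty\}
\]
be the cone on $K$, and let $\Sigma$ consist of its base and its apex. The decompositions
\[
M=K\cup(V\times\R)\cup\{*\},\qquad N=N_0\cup(V_L\times\R)\cup\{*\}
\]
make $M$ and $N$ into manifolds over $Y$. The map $\pi\colon M\to Y$ does not depend on $i$, while the map from $N$ does. Both manifolds are acyclic along $\Sigma$. Since $V_L\sim V$, Lemma \ref{lem:fill} gives equivalences $\cC_S(N)\simeq\cC_S(M)$ on $Y^S_\Sigma$, natural in $S$.

Apply the functor $\Hom(\one,-)$ from $\cD$ to $k$-modules. It is lax monoidal and preserves limits and filtered colimits. Since $M\to Y$ is a constant sequence, the image of $\cC_S(M)$ maps naturally to the direct image of the constant sheaf $k$ on $\Conf_S(M)$. Moreover $\pi$ is injective over $\Sigma$, so all of $\Conf_S(M)$ lies over $Y^S_\Sigma$. We obtain algebra maps
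\[
C^*(\Conf_S(N);k)\to\Hom\bigl(\one,\cC_S(N)(Y^S_\Sigma)\bigr)\simeq\Hom\bigl(\one,\cC_S(M)(Y^S_\Sigma)\bigr)\to C^*(\Conf_S(M);k).
\]
The configuration spaces are simply connected of finite type. By Mandell's theorem these algebra maps come from maps $g_S\colon\Conf_S(M)_p\to\Conf_S(N)_p$, natural in $S$.

We first identify $g=g_{\{1\}}$ on cohomology. Along the base of $Y$, the sheaves $\cC_{\{1\}}(M)$ and $\cC_{\{1\}}(N)$ are both the initial sheaf of algebras. Together with Proposition \ref{prop:surgery}(ii), this shows that $fg$ restricts on $K$ to the inclusion. By the degree condition in Definition \ref{def:sim}, the map $g$ commutes with the degree one maps $M\to\Sigma V\to S^d$ and $N\to\Sigma V_L\to S^d$. Since $M$ is $K$ with one $d$-cell attached, $fg$ is the identity on $H^*(M;\Z_p)$.

It remains to see that each $g_S$ is an equivalence. The map forgetting one point is a fibration over $\Conf_S(M)$ with fibre $M\setminus S$, and it remains a fibration after $p$-completion. For $S\neq\emptyset$, the cohomology of the fibre agrees with that of $M$ in degrees at most $d-2$ and vanishes in degrees at least $d$. In the remaining degree,
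\begin{equation}\label{eq:fibre}
H^{d-1}(M\setminus S)=\ker\Bigl(\bigoplus_{s\in S}H^d(M,M\setminus s)\to H^d(M)\Bigr),\qquad H^d(M,M\setminus s)\cong H^d(M).
\end{equation}
These identifications use only maps that forget points, and the $g_S$ commute with such maps. So the map of fibres induces on cohomology the isomorphism determined by $(f^*)^{-1}$. By induction on $|S|$, all $g_S$ are equivalences. \qed

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:integral}

The Serre spectral sequences of the tower
\[
\Conf_n(M)\to\Conf_{n-1}(M)\to\dots\to M
\]
define a finite filtration of $H^*(\Conf_n(M);\Q)$. Its quotients are subquotients of
\[
\bigotimes_{j=0}^{n-1}H^*(M\setminus\{j\text{ points}\};\Q),
\]
and the same holds for $N$. For each $p$ the maps $g_S$ form an equivalence of towers, so $g_{\{1,\dots,n\}}$ preserves these filtrations over $\Q_p$. By the last paragraph of Section \ref{sec:padic}, its effect on the quotients is induced by the isomorphism of tensor products determined by $f$. This isomorphism is defined over $\Q$ and does not depend on $p$.

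Proposition \ref{prop:arith} below therefore applies to the Postnikov truncations of $\Conf_n(M)$ and $\Conf_n(N)$ in degree $nd+1$, and shows that they are $\Sigma_n$-equivalent. The configuration spaces have the equivariant homotopy types of free $\Sigma_n$-complexes of dimension at most $nd$. So the equivalence of truncations lifts to an equivariant map $\Conf_n(M)\to\Conf_n(N)$, which is an isomorphism on homology. The spaces are simply connected and the actions are free, so it is an equivariant homotopy equivalence. \qed

\appendix

\section{Assembling the primes}\label{app:arith}

Spaces with equivalent $p$-completions for all $p$ need not be equivalent. They are equivalent if the $p$-adic equivalences agree up to unipotent automorphisms. The argument is that of Sullivan \cite[Section 10]{Su2} and Wilkerson \cite{Wi}. We include it because we need it in the presence of a group action. Actions and equivariant maps are meant in the homotopy coherent sense.

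\begin{prop}\label{prop:arith}
Let a finite group $G$ act on simply connected spaces $X$ and $X'$ whose homotopy groups are finitely generated and vanish above degree $D$. Suppose that $H^{\leq D}(X;\Q)$ and $H^{\leq D}(X';\Q)$ carry finite filtrations, and let $\alpha$ be an isomorphism between the associated graded spaces. Assume that for every prime $p$ there is a $G$-equivalence $X_p\to X'_p$ that preserves the filtrations and induces $\alpha\otimes\Q_p$. Then $X$ and $X'$ are $G$-equivalent.
\end{prop}

\begin{proof}
Let $\cM$ and $\cM'$ be the $G$-equivariant minimal models. The equivariant isomorphisms $\cM'\to\cM$ that preserve the filtrations and induce $\alpha$ form an affine variety $I$ over $\Q$. Let $U$ be the algebraic group of equivariant automorphisms of $\cM$ that preserve the filtration and induce the identity on its quotients. Since $\cM$ is generated in degrees at most $D$, the group $U$ is unipotent \cite[Section 6]{Su2}. By hypothesis $I$ is nonempty, so it is a $U$-torsor. Torsors under unipotent groups have rational points.

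Write $\hat X=\prod_pX_p$ and $\mathbb A=\hat\Z\otimes\Q$. The given maps combine to an equivalence $\hat g\colon\hat X\to\hat X'$, whose rationalization is represented by a point of $I(\mathbb A)$. We will change $\hat g$ by a self-equivalence of $\hat X$ so that this point becomes rational. Then $\hat g$ and a rational equivalence agree as maps to the rationalization of $\hat X'$, and the arithmetic square gives a $G$-equivalence $X\to X'$.

We claim that every $u\in U(\Q)$ has a positive power that is realized by a $G$-self-equivalence of $X$. We argue by induction over the Postnikov stages $X_j$, replacing $u$ by a power whenever needed. Suppose that $u$ is realized on $X_{j-1}$ by $v$. Since $u$ is unipotent, a power of it preserves the lattice $\pi_jX/\text{torsion}$. A further power lifts to a $G$-automorphism $w$ of $\pi_jX$, because the extension class lies in a finite group. The pair $(v,w)$ fixes the equivariant Postnikov invariant modulo torsion. The torsion subgroup is finite, so a power of $(v,w)$ fixes the invariant and lifts to $X_j$. The lift differs from the corresponding power of $u$ by an element
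\[
x\in H^j(X_{j-1};\pi_jX\otimes\Q)^G .
\]
Passing to $a$-th powers replaces $x$ by $(1+u+\dots+u^{a-1})x$. As $u$ is unipotent, this class is integral for suitable $a$, and we can correct the lift by it. This proves the claim.

It follows that there is a Malcev basis $u_1,\dots,u_r$ of $U(\Q)$ whose elements are realized on $X$. The group of homotopy classes of $G$-self-equivalences of $\hat X$ is profinite. So all products $u_1^{a_1}\cdots u_r^{a_r}$ with $a_j\in\hat\Z$ are realized on $\hat X$. These products form an open subset of $U(\mathbb A)$. Since $U$ is an affine space, $I(\Q)$ is dense in $I(\mathbb A)$. Hence one of these products moves the point defined by $\hat g$ into $I(\Q)$.
\end{proof}

\begin{thebibliography}{BFMW}

\bibitem[ACM]{ACM} D. R. Anderson, F. X. Connolly and H. J. Munkholm, \emph{A comparison of continuously controlled and controlled $K$-theory}, arXiv:math/9409211.

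\bibitem[AK]{AK} M. Aouina and J. R. Klein, \emph{On the homotopy invariance of configuration spaces}, Algebr. Geom. Topol. 4 (2004), 813--827.

\bibitem[BH]{BH} P. Boavida de Brito and G. Horel, \emph{On the formality of the little disks operad in positive characteristic}, J. London Math. Soc. 104 (2021), 634--667.

\bibitem[BW1]{BW1} P. Boavida de Brito and M. Weiss, \emph{Spaces of smooth embeddings and configuration categories}, J. Topol. 11 (2018), 65--143.

\bibitem[BW2]{BW2} P. Boavida de Brito and M. Weiss, \emph{The configuration category of a product}, Proc. Amer. Math. Soc. 146 (2018), 4497--4512.

\bibitem[BFMW]{BFMW} J. Bryant, S. Ferry, W. Mio and S. Weinberger, \emph{Topology of homology manifolds}, Ann. of Math. 143 (1996), 435--467.

\bibitem[CW]{CW} R. Campos and T. Willwacher, \emph{A model for configuration spaces of points}, Algebr. Geom. Topol. 23 (2023); arXiv:1604.02043.

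\bibitem[Ch]{Ch} T. A. Chapman, \emph{Controlled simple homotopy theory and applications}, Lecture Notes in Math. 1009, Springer, 1983.

\bibitem[CH]{CH} J. Cirici and G. Horel, \emph{On the $\ell$-adic homotopy type of configuration spaces}, arXiv:2606.31949.

\bibitem[Dr]{Dr} V. G. Drinfeld, \emph{On quasitriangular quasi-Hopf algebras and on a group that is closely connected with $\mathrm{Gal}(\overline\Q/\Q)$}, Leningrad Math. J. 2 (1991), 829--860.

\bibitem[DK]{DK} A. Durfee and L. Kauffman, \emph{Periodicity of branched cyclic covers}, Math. Ann. 218 (1975), 157--174.

\bibitem[Fr]{Fr} B. Fresse, \emph{Homotopy of operads and Grothendieck--Teichm\"uller groups, Part 1}, Math. Surveys Monogr. 217, Amer. Math. Soc., 2017.

\bibitem[Ho]{Ho} G. Horel, \emph{Profinite completion of operads and the Grothendieck--Teichm\"uller group}, Adv. Math. 321 (2017), 326--390.

\bibitem[I1]{I1} N. Idrissi, \emph{The Lambrechts--Stanley model of configuration spaces}, Invent. Math. 216 (2019), 1--68.

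\bibitem[I2]{I2} N. Idrissi, \emph{Homotopy invariance of configuration spaces I: Highly connected manifolds}, arXiv:2612.11876.

\bibitem[Ka]{Ka} L. H. Kauffman, \emph{Branched coverings, open books and knot periodicity}, Topology 13 (1974), 143--160.

\bibitem[Ke]{Ke} M. Kervaire, \emph{Les n\oe uds de dimensions sup\'erieures}, Bull. Soc. Math. France 93 (1965), 225--271.

\bibitem[KS]{KS} R. C. Kirby and L. C. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Stud. 88, Princeton Univ. Press, 1977.

\bibitem[Kn]{Kn} B. Knudsen, \emph{Higher enveloping algebras}, Geom. Topol. 22 (2018), 4013--4066.

\bibitem[Le]{Le} N. Levitt, \emph{Spaces of arcs and configuration spaces of manifolds}, Topology 34 (1995), 217--230.

\bibitem[LS]{LS} R. Longoni and P. Salvatore, \emph{Configuration spaces are not homotopy invariant}, Topology 44 (2005), 375--380.

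\bibitem[Lu1]{HTT} J. Lurie, \emph{Higher topos theory}, Ann. of Math. Stud. 170, Princeton Univ. Press, 2009.

\bibitem[Lu2]{HA} J. Lurie, \emph{Higher algebra}, 2017.

\bibitem[Lu3]{DAG} J. Lurie, \emph{Derived algebraic geometry XIII: Rational and $p$-adic homotopy theory}, 2011.

\bibitem[Mal]{Mal} C. Malin, \emph{An elementary proof of the homotopy invariance of stabilized configuration spaces}, arXiv:2208.05947.

\bibitem[Man]{Man} M. A. Mandell, \emph{$E_\infty$ algebras and $p$-adic homotopy theory}, Topology 40 (2001), 43--94.

\bibitem[Pe]{Pe} E. K. Pedersen, \emph{Controlled algebraic $K$-theory, a survey}, Geometry and topology: Aarhus (1998), Contemp. Math. 258, Amer. Math. Soc., 2000, 351--368.

\bibitem[PQR]{PQR} E. K. Pedersen, F. Quinn and A. Ranicki, \emph{Controlled surgery with trivial local fundamental groups}, High-dimensional manifold topology, World Scientific, 2003, 421--426.

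\bibitem[Q1]{Q1} F. Quinn, \emph{Ends of maps, I}, Ann. of Math. 110 (1979), 275--331.

\bibitem[Q2]{Q2} F. Quinn, \emph{Geometric algebra}, Algebraic and geometric topology, Lecture Notes in Math. 1126, Springer, 1985, 182--198.

\bibitem[Q3]{Q3} F. Quinn, \emph{Controlled $K$-theory I: Basic theory}, arXiv:math/0402396.

\bibitem[Ra1]{Ra1} A. Ranicki, \emph{Additive $L$-theory}, $K$-Theory 3 (1989), 163--195.

\bibitem[Ra2]{Ra2} A. Ranicki, \emph{High-dimensional knot theory}, Springer, 1998.

\bibitem[Su1]{Su1} D. Sullivan, \emph{Genetics of homotopy theory and the Adams conjecture}, Ann. of Math. 100 (1974), 1--79.

\bibitem[Su2]{Su2} D. Sullivan, \emph{Infinitesimal computations in topology}, Publ. Math. IH\'ES 47 (1977), 269--331.

\bibitem[To]{To} B. Totaro, \emph{Configuration spaces of algebraic varieties}, Topology 35 (1996), 1057--1067.

\bibitem[Wa]{Wa} C. T. C. Wall, \emph{Surgery on compact manifolds}, second edition, Math. Surveys Monogr. 69, Amer. Math. Soc., 1999.

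\bibitem[Wi]{Wi} C. W. Wilkerson, \emph{Applications of minimal simplicial groups}, Topology 15 (1976), 111--130.

\bibitem[Ya]{Ya} M. Yamasaki, \emph{$L$-groups of crystallographic groups}, Invent. Math. 88 (1987), 571--602.

\end{thebibliography}

\end{document}
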